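# Optimal hardness of robust mean estimation and sparse regression without the Small-Set Expansion Hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hopkins and Li asked whether a polynomial-time algorithm can estimate the mean of a resilient distribution from ε-contaminated samples with error $o(\sqrt\varepsilon)$. We prove that it cannot under the randomized Exponential Time Hypothesis, even when the distribution is as resilient as a Gaussian. The previous lower bound required a nonstandard strengthening of the Small-Set Expansion Hypothesis. The same construction proves the Axiotis–Sviridenko conjecture on sparse least squares assuming only P ≠ NP, with the exact constant: at condition number κ, the threshold for the sparsity blow-up is κ.

## 1. Introduction

### 1.1 Robust mean estimation

We receive samples from $(1-\varepsilon)D+\varepsilon D'$ on $\mathbb R^d$, where $D'$ is arbitrary, and must estimate the mean μ of $D$. The distribution $D$ is *$(\sigma,\rho)$-resilient* if conditioning on any event of probability at least $1-\rho$ moves its mean by at most σ. Put
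$$\psi(\rho)=\rho\sqrt{\ln(e/\rho)}.$$
A standard Gaussian is $(O(\psi(\rho)),\rho)$-resilient. For any distribution with this resilience, error $O(\psi(\varepsilon))$ is achievable in exponential time [SCV18].

The best previous results on efficient algorithms are as follows.

- Covariance $\preceq I$ allows error $O(\sqrt\varepsilon)$ in polynomial time [DKK+17, SCV18].
- For sub-Gaussian distributions, error $O_t(\varepsilon^{1-1/t})$ is achievable in polynomial time for every fixed $t$ [DHPT24]. Statistical-query bounds suggest that the exponent of the running time must grow with $t$ [DKK+22].
- Under bounded higher moments, one can beat $\sqrt\varepsilon$ when ε is polynomially small in $d$ [HT26].
- Hopkins and Li [HL19] asked whether resilience with $\sigma\ll\sqrt\varepsilon$ allows error $o(\sqrt\varepsilon)$. They showed that *certifying* resilience is hard under the Small-Set Expansion Hypothesis (SSEH). For estimation itself, they needed to introduce a stronger "Unique" SSEH.

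We answer their question under a standard assumption. The randomized Exponential Time Hypothesis (rETH) says that, for some $c>0$, 3-SAT on $n$ variables has no bounded-error algorithm running in time $2^{cn}$.

Let $C$ be a sufficiently large absolute constant. Let $\mathcal D(\rho_0)$ be the class of distributions that have covariance $\preceq I$ and are $(C\psi(\rho),\rho)$-resilient for every $\rho\in[\rho_0,1/2]$.

**Theorem 1.** *Assume rETH. Fix $0<\rho_0\le\varepsilon\le1/4$ and $\gamma\in(0,1)$. No randomized algorithm running in time $d^{(\log d)^{1-\gamma}}$ can, for every $D\in\mathcal D(\rho_0)$, use ε-contaminated samples to output $\hat\mu$ with*
$$\|\hat\mu-\mu\|\le\sqrt\varepsilon/4$$
*with probability at least $2/3$.*

The optimal polynomial-time error on this class is therefore $\Theta(\sqrt\varepsilon)$, while the statistical error is $O(\varepsilon\sqrt{\log(1/\varepsilon)})$. Our distributions can have heavy tails at probabilities far below $\rho_0$. Thus we do not settle the companion question of [HL19] about bounded $p$-th moments.

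### 1.2 Sparse least squares

Define
$$\operatorname{gain}(x)=\|b\|^2-\|Ax-b\|^2,\qquad \mathrm{OPT}_k=\max_{\|x\|_0\le k}\operatorname{gain}(x).$$
Axiotis and Sviridenko [AS21] match $\mathrm{OPT}_k$, up to an additive tolerance, using $O(\kappa k)$ nonzero coordinates. Here κ is a restricted condition number of $A^TA$. They conjectured that no polynomial-time algorithm achieves $O(\kappa^{1-\gamma}k)$. Lin, Mirrokni and Woodruff [LMW26] recently proved this assuming SSEH. We remove that hypothesis and determine the constant.

**Theorem 2.** *Consider rational instances in which the spectrum of $A^TA$ lies in $[1/\kappa,1]$.*

*(a) For all fixed rational $\kappa>1$ and $\eta>0$, it is NP-hard to distinguish*
$$\mathrm{OPT}_k\ge(1-\eta)\kappa k\qquad\text{from}\qquad \mathrm{OPT}_s\le s+\eta k\ \text{ for all }s\le\kappa k.$$

*(b) Given κ, $\theta\ge1$, an integer $r\ge1$ and a tolerance $\epsilon_0>0$, a deterministic polynomial-time algorithm finds $x$ with*
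$$\|x\|_0\le\theta k+r,\qquad \operatorname{gain}(x)\ge\min\Big\{1,\frac{\theta}{(1+1/r)\kappa}\Big\}\mathrm{OPT}_k-\epsilon_0 .$$

Taking $r=\lceil\sqrt{\kappa k}\rceil$ and $\theta=(1+1/r)\kappa$ shows that $\kappa k+2\sqrt{\kappa k}+1$ coordinates suffice to match $\mathrm{OPT}_k$. By (a), doing so with $c\kappa k$ coordinates is NP-hard for every $c<1$. Restricted condition numbers never exceed the full one, so the conjecture follows from P ≠ NP (from NP ⊄ BPP for randomized algorithms).

### 1.3 The method

Natarajan and Wu [NW14] proved that certifying restricted isometry is hard under SSEH. They factor a graph Laplacian as $M^TM$, so that a small non-expanding set becomes a sparse vector that $M$ nearly annihilates. Their sparse Cheeger inequality supplies the converse when all sets, even those much larger than the planted one, expand almost perfectly.

We use the same factorization and the same near-perfect gap. We construct an operator $K=FF^*$ with $0\preceq K\preceq I$, which plays the role of the adjacency matrix. The rows of $F$ are the data in Theorem 1. A Cholesky factor of the regularized Laplacian $I-(1-1/\kappa)K$ is the design matrix in Theorem 2.

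For graphs, the sparse Cheeger inequality shows that controlling indicator vectors also controls all sparse vectors. Our two problems need control of indicators only. If $K$ may have negative entries, this is a weaker requirement, and we can meet it without SSEH.

The obstacle is that a cheating vector can concentrate on a small part of the instance. We therefore sample the instance at many widely separated scales. An honest vector looks like a set of the same measure at every scale. Each localized piece of a cheating vector can imitate such a set at only one scale.

## 2. The multiscale sampler

For finite sets $V$ and Σ, give $\mathcal H=(\mathbb R^\Sigma)^V$ the inner product
$$\langle z,z'\rangle=\mathbb E_{v\in V}\sum_{a\in\Sigma}z_v(a)z'_v(a).$$
Write $\operatorname{peak}(z)=\mathbb E_v\|z_v\|_\infty$. A labeling $\ell:V\to\Sigma$ defines the unit vector $h_\ell$ with blocks $e_{\ell(v)}$. Let $z^{-\ell}$ denote $z$ with all entries $z_v(\ell(v))$ set to zero.

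Fix integers $1/\delta\ge2$ and $J\ge2$. The sampler does the following.

1. Choose $j\in\{1,\dots,J\}$ uniformly, and set $M=J^{2j}$.
2. Choose $v_1,\dots,v_M\in V$ independently and uniformly.
3. Choose independent bits $\xi_{i,a}$ of mean $\delta/M$, for $i\le M$ and $a\in\Sigma$.

For $z\in\mathcal H$ define
$$F_z=\delta^{-1/2}\sum_{i\le M}\sum_{a\in\Sigma}z_{v_i}(a)\,(\xi_{i,a}-\delta/M).$$
Let $\mathcal G$ denote the outcome of steps 1 and 2. Then
$$\mathbb E[F_z\mid\mathcal G]=0,\qquad \mathbb EF_z^2\le\|z\|^2. \tag{1}$$

**Lemma 3.** *There is an absolute constant $C_1$ with the following property. For all δ and $\rho_0\in(0,1/2]$ there are a power of two $J\ge1/\rho_0$ and a number $\tau>0$, independent of $V$ and Σ, such that*
$$\mathbb E\,|F_z|\mathbf 1_E\le C_1\psi(\rho)$$
*whenever $\|z\|\le1$, $\operatorname{peak}(z)\le\tau$, $\rho\in[\rho_0,1/2]$ and $\Pr E\le\rho$.*

*Proof.* Put
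$$R_i=\|z_{v_i}\|_2,\qquad s^2=\frac1M\sum_iR_i^2,\qquad B=\delta^{-1/2}\max_i\|z_{v_i}\|_\infty .$$
Then $\mathbb ER_1^2\le1$ and $\mathbb EB\le\delta^{-1/2}J^{2J}\tau$. We claim that
$$\mathbb E(s-1)_+\le3/\sqrt J. \tag{2}$$

Split $s^2=s_1^2+s_2^2+s_3^2$ according to whether $R_i^2$ lies in $[0,M/J]$, $(M/J,MJ]$ or $(MJ,\infty)$.

- Given $j$, the variable $s_1^2$ has mean at most 1 and variance at most $M^{-1}(M/J)=1/J$. Hence $\mathbb E(s_1-1)_+\le\mathbb E(s_1^2-1)_+\le J^{-1/2}$.
- The intervals $(J^{2j-1},J^{2j+1}]$ are disjoint. Averaging over $j$ gives $\mathbb Es_2^2\le1/J$.
- We have $s_3\le M^{-1/2}\sum_iR_i\mathbf 1[R_i^2>MJ]\le s^2/\sqrt J$. Hence $\mathbb Es_3\le J^{-1/2}$.

Since $s\le s_1+s_2+s_3$, this proves (2).

Given $\mathcal G$, the variable $F_z$ is a sum of independent centered terms, each bounded by $B$, with total variance at most $s^2$. By Bernstein's inequality, its conditional $L_p$ norm is at most $C_0(s\sqrt p+Bp)$ for all $p\ge1$, where $C_0$ is absolute.

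Take $p=\ln(e/\rho)$ and $\pi=\Pr[E\mid\mathcal G]$. Hölder's inequality gives
$$\mathbb E[|F_z|\mathbf 1_E\mid\mathcal G]\le C_0\sqrt p\,\pi^{1-1/p}+C_0p\big((s-1)_++B\big).$$
By Jensen's inequality, $\mathbb E\pi^{1-1/p}\le\rho^{1-1/p}\le e\rho$. Therefore
$$\mathbb E|F_z|\mathbf 1_E\le eC_0\psi(\rho)+C_0\ln(e/\rho_0)\big(3J^{-1/2}+\delta^{-1/2}J^{2J}\tau\big).$$
Choose $J$, and then τ, so that the last term is at most $\rho_0\le\psi(\rho)$. ∎

## 3. Proof of Theorem 1

For estimation, the YES case must have essentially one bad direction, so that deleting one small event restores resilience. This is what the uniqueness assumption in [HL19] provides. We obtain it from the following proposition, proved in Section 4.

**Proposition 4.** *Fix $\tau>0$. Let φ be a 3-CNF with $N$ clauses and at most one satisfying assignment. In time $2^{N^{1/2+o(1)}}$ one can construct $V$, Σ and a rational basis of a subspace $Z\subseteq\mathcal H$, with $|V|$ a power of 4, such that:*

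- *If φ is unsatisfiable, then $\operatorname{peak}(z)\le\tau\|z\|$ for all $z\in Z$.*
- *If φ is satisfiable, there is a labeling ℓ with $h_\ell\in Z$ and $\operatorname{peak}(z^{-\ell})\le\tau\|z\|$ for all $z\in Z$.*

Choose $\delta\in(\varepsilon/4,\varepsilon]$ to be a power of $1/4$. Take $J,\tau$ from Lemma 3 and $Z$ from Proposition 4. Identify $\mathcal H$ isometrically with $\mathbb R^d$, where $d=|V||\Sigma|$, by $z\mapsto|V|^{-1/2}z$.

Let $X\in Z$ be the random vector with $\langle X,z\rangle=F_z$ for all $z\in Z$. It has rational entries and can be sampled exactly in time $2^{N^{1/2+o(1)}}$.

For any $Z$-valued random vector $W$ with mean μ, and any event $E$ of probability at most $1/2$,
$$\|\mathbb E[W\mid E^c]-\mu\|\le2\sup_{z\in Z,\ \|z\|\le1}\mathbb E\,|\langle W-\mu,z\rangle|\mathbf 1_E. \tag{3}$$
Set $C=2(C_1+1)$.

**Unsatisfiable case.** By (1), (3) and Lemma 3, the law $D$ of $X$ lies in $\mathcal D(\rho_0)$ and has mean zero. It is an ε-contamination of itself.

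**Satisfiable case.** Obtain $X^\circ$ from $X$ by resetting the $M$ bits $\xi_{i,\ell(v_i)}$ to zero, and let $D$ be its law. Given $\mathcal G$, these bits are already all zero with probability $(1-\delta/M)^M\ge1-\varepsilon$, independently of the other bits. So the law of $X$ dominates $(1-\varepsilon)D$, and is an ε-contamination of $D$.

For $z\in Z$ with $\|z\|\le1$,
$$\langle X^\circ,z\rangle=F_{z^{-\ell}}-\sqrt\delta\,T_z,\qquad T_z=\frac1M\sum_iz_{v_i}(\ell(v_i)).$$
Here $\mathbb E[T_z\mid j]=\langle h_\ell,z\rangle$ and $\operatorname{Var}T_z\le\|z-z^{-\ell}\|^2/J^2$. In particular, $D$ has mean $\mu=-\sqrt\delta\,h_\ell$.

The two terms are uncorrelated by (1), so
$$\operatorname{Var}\langle X^\circ,z\rangle\le\|z^{-\ell}\|^2+\|z-z^{-\ell}\|^2\le1.$$
If $\rho\in[\rho_0,1/2]$ and $\Pr E\le\rho$, then Lemma 3 applied to $z^{-\ell}$ gives
$$\mathbb E|\langle X^\circ-\mu,z\rangle|\mathbf 1_E\le C_1\psi(\rho)+1/J\le(C_1+1)\psi(\rho).$$
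By (3), $D\in\mathcal D(\rho_0)$.

**Conclusion.** The mean has norm 0 in the first case and $\sqrt\delta>\sqrt\varepsilon/2$ in the second. An estimator with error $\sqrt\varepsilon/4$ therefore decides φ. Since $\log d\le N^{1/2+o(1)}$, an estimator as in Theorem 1 does so in total time $2^{o(N)}$.

For any $c>0$, the sparsification lemma [IPZ01] writes an $n$-variable 3-CNF as an equivalent disjunction of at most $2^{cn}$ 3-CNFs with $O_c(n)$ clauses each. If the original has at most one solution, so does each of these. Thus Unique 3-SAT has a randomized $2^{cn}$-time algorithm for every $c>0$. By [CIKP08], so does 3-SAT, contradicting rETH. ∎

## 4. A subspace with one peaked direction

Throughout this section $\mathbb F=\mathbb F_q$, where $q$ is a large constant power of two.

### 4.1 Encoding a formula in a small matrix

**Lemma 5.** *From a 3-CNF φ with $N$ clauses one can construct, in polynomial time, a family $\mathcal Q$ of quadratic forms in $(a,b)\in\mathbb F^m\times\mathbb F^m$, where $m=N^{1/2+o(1)}$ is even. The family contains $\langle a,b\rangle$. The matrices $\Gamma\in\mathbb F^{m\times m}$ satisfying*
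$$Q(a,\Gamma a)=0\qquad\text{for all }a\in\mathbb F^m,\ Q\in\mathcal Q$$
*are in bijection with the satisfying assignments of φ.*

*Proof.* We may assume that every variable occurs and, by repeating literals, that every clause has three literals.

**Step 1: entrywise equations.** Let $f=\lceil\sqrt{\log_2N}\rceil$, and let $B$ be the least power of two with $B^{2f}\ge3N$. Then $B=N^{o(1)}$ and $n:=(3B)^f=N^{1/2+o(1)}$.

Give each literal occurrence its own cell in a $B^f\times B^f$ array. Let $U$ indicate the used cells and $T$ the positive literals. Let the permutation π cycle the occurrences of each variable, and let σ cycle the three cells of each clause. Both fix unused cells. Writing ∘ for the entrywise product, satisfying assignments correspond bijectively to arrays $X$ over $\mathbb F$ with
$$X\circ X=X,\quad U\circ X=X,\quad\pi X=X,\quad (X+T)\circ\sigma(X+T)\circ\sigma^2(X+T)=0.$$

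By the Beneš network [Ben64], any permutation of the cells is a product of $O(\log N)$ layers. Each layer swaps some pairs of cells whose addresses differ in one fixed bit. It has the form $X\mapsto X+S\circ(X+X')$, where $S$ is a constant array and $X'$ is a row or column permutation of $X$. The equations can therefore be evaluated with $O(\log N)$ additions, entrywise products and multiplications by constant matrices.

**Step 2: removing entrywise products.** We adapt Strassen's degeneration of matrix multiplication [Str87]. Index $n\times n$ matrices by $\{-B,\dots,2B-1\}^f$, and place the arrays in the corner indexed by $\{0,\dots,B-1\}^f$. Add the equation $X=PXP$, where $P$ is the diagonal projector onto this index set.

Let $t$ be a formal variable. On $3B\times3B$ matrices define, for $0\le i,j<B$,
$$\Psi_1E_{ij}=t^{2(i-j)^2}E_{ij},\qquad\Psi_2E_{ij}=t^{2(i-j)^2}E_{j,2j-i},\qquad\Psi_3E_{i,2j-i}=t^{-4(i-j)^2}E_{ij}.$$
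Each map sends all other matrix units to zero. For arrays $X,Y$ in the corner,
$$X\circ Y=[t^0]\;\Psi_3^{\otimes f}\big(\Psi_1^{\otimes f}(X)\,\Psi_2^{\otimes f}(Y)\big). \tag{4}$$
Indeed, the matrix product consists of terms $X_{ij}Y_{i'j}$ in position $(i,2j-i')$. If such a term survives $\Psi_3^{\otimes f}$, its exponent is
$$2|i-j|^2+2|i'-j|^2-|i+i'-2j|^2=|i-i'|^2.$$
This vanishes exactly when $i=i'$, and in that case the term survives and lands in position $(i,j)$.

Apply each tensor power one factor at a time. Each such application is a sum of $B^2$ maps $X\mapsto t^cLXL'$ with $L,L'$ constant. All exponents are $O(fB^2)$ in absolute value, and we store Laurent polynomials by their coefficient matrices. So (4) costs $\operatorname{poly}(B,f)=N^{o(1)}$ matrix additions and multiplications.

Name every intermediate matrix. This gives $\nu=N^{o(1)}$ unknown $n\times n$ matrices, with equations of the forms
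$$X_k=\text{constant},\qquad X_k=X_i+X_j,\qquad X_k=X_iX_j. \tag{5}$$
The array $X$ determines all intermediate matrices, so the number of solutions is unchanged.

**Step 3: quadratic forms.** Introduce further unknowns $X'_1,\dots,X'_\nu$, and stack all $2\nu$ unknowns into a matrix $R$. Impose, for all $x_1,x_2\in\mathbb F^n$,
$$\langle X'_kx_1,x_2\rangle=\langle x_1,X_kx_2\rangle.$$
This forces $X'_k=X_k^T$. As in Freivalds' test, $X_k=X_iX_j$ then becomes
$$\langle x_1,X_kx_2\rangle=\langle X'_ix_1,X_jx_2\rangle.$$
The linear equations in (5) are tested in the same way. All these conditions are bilinear in $(x_1,Rx_1)$ and $(x_2,Rx_2)$.

Let $m=2(2\nu+1)n$. Write $a=(x_1,y_1,x_2,y_2)$ and $b=(c_1,g_1,c_2,g_2)$, with $x_i,c_i\in\mathbb F^n$ and $y_i,g_i\in\mathbb F^{2\nu n}$. Let $\mathcal Q$ consist of:

- the bilinear conditions above, with $g_i$ in place of $Rx_i$;
- the four forms $Q_{ij}=\langle c_i,x_j\rangle+\langle y_i,g_j\rangle$, for $i,j\in\{1,2\}$;
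- the form $Q_{11}+Q_{22}=\langle a,b\rangle$.

It remains to show that the $Q_{ij}$ vanish on the graph $b=\Gamma a$ exactly when $g_i=Rx_i$ and $c_i=R^Ty_i$ for a single matrix $R$. Sufficiency is immediate in characteristic two.

For necessity, the cross terms of $Q_{ii}$ show that $(c_i,g_i)$ depends only on $(x_i,y_i)$. Now let $i\ne j$. Setting $y_i=0$ in $Q_{ij}$ shows that $c_i$ does not depend on $x_i$. Setting $x_j=0$ shows that $g_j$ does not depend on $y_j$. Thus $g_j=R_jx_j$ and $c_i=R_j^Ty_i$ for some $R_j$. Finally, $Q_{11}=0$ gives $R_1=R_2$. ∎

### 4.2 Cones with large additive energy

For a set $S$ in an $\mathbb F_2$-vector space, let $\mathsf E(S)$ count the quadruples in $S^4$ with sum zero. We use the following combination of the Balog–Szemerédi–Gowers theorem and Ruzsa's theorem in bounded torsion (see [TV06]).

> For every $\eta>0$ there is $c\in(0,1]$ such that, if $\mathsf E(S)\ge\eta|S|^3>0$, then some coset of an $\mathbb F_2$-subspace $L$ with $|L|\le|S|$ contains at least $c|S|$ points of $S$.

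We need an $\mathbb F_q$-subspace, with constants independent of $q$.

**Lemma 6.** *For every $\eta>0$ there is $\eta'>0$ such that the following holds for all sufficiently large powers of two $q$ and all $n$. If $S\subseteq\mathbb F^n$ is invariant under $\mathbb F^\times$ and $\mathsf E(S)\ge\eta|S|^3>0$, then some $\mathbb F$-subspace $H$ satisfies $|H|\le|S|/\eta'$ and $|S\cap H|\ge\eta'|S|$.*

*Proof.* Take $c$ and a coset $x+L$ as above. Each set $S_\lambda=S\cap\lambda(x+L)$, for $\lambda\in\mathbb F^\times$, has at least $c|S|$ points. By Cauchy–Schwarz, $\mathbb E_{\lambda,\mu}|S_\lambda\cap S_\mu|\ge c^2|S|$. Also $|S_\lambda\cap S_\mu|\le|L\cap(\lambda/\mu)L|\le|S|$. Hence
$$\Lambda=\{\lambda\in\mathbb F^\times:|L\cap\lambda L|\ge c^2|S|/2\}$$
has density at least $c^2/2$. It contains 1 and is closed under inversion.

Let $G$ be the group generated by Λ. Along a shortest path $g_0,g_1,\dots$ in its Cayley graph, the sets $g_{3i}\Lambda$ are disjoint. So the graph has diameter at most $6/c^2$.

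On $\mathbb F_2$-subspaces use the metric $\Delta(A,A')=\dim A+\dim A'-2\dim(A\cap A')$, which is invariant under nonzero scalars. For $\lambda\in\Lambda$ we have $\Delta(L,\lambda L)\le2\log_2(2/c^2)$. Therefore
$$\Delta(L,gL)\le D_0:=12c^{-2}\log_2(2/c^2)\qquad(g\in G).$$

We now find an invariant subspace near $L$, in the spirit of [BL89]. The function $\Phi(A)=\mathbb E_{g\in G}\Delta(A,gL)$ is $G$-invariant. Since $(A+A')\cap gL\supseteq(A\cap gL)+(A'\cap gL)$, it satisfies
$$\Phi(A+A')+\Phi(A\cap A')\le\Phi(A)+\Phi(A').$$
So the sum $H$ of all minimizers of Φ is itself a minimizer, and it is $G$-invariant. It follows that
$$\Delta(H,L)=\Phi(H)\le\Phi(L)\le D_0.$$

The scalars λ with $\lambda H\subseteq H$ form a subfield containing $G$. For large $q$ we have $|G|>\sqrt q$, so this subfield is $\mathbb F$.

Put $\eta'=c2^{-D_0}$. Then $|H|\le2^{D_0}|L|\le|S|/\eta'$. The coset $x+L$ meets at most $2^{D_0}$ cosets of $H$, so some coset $y+H$ contains at least $\eta'|S|$ points of $S$. If $y\notin H$, then each of the $q-1$ disjoint cosets $\lambda y+H$ contains that many points. This is impossible for large $q$, so $y\in H$. ∎

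### 4.3 Proof of Proposition 4

Take $\mathcal Q$ from Lemma 5, with $q$ large in terms of τ. Let $V=\Sigma=\mathbb F^m$. Call $(a,b)$ *valid* if every form in $\mathcal Q$ vanishes there. With $\chi(x)=(-1)^{\operatorname{Tr}x}$, define
$$\hat z(a,a')=\sum_bz_a(b)\,\chi(\langle b,a'\rangle).$$
By Parseval's identity, $z\mapsto\hat z$ is an isometry from $\mathcal H$ to $L^2(\mathbb F^m\times\mathbb F^m)$ with the uniform measure. The group $\mathrm{SL}_2(\mathbb F)$ acts on pairs $(a,a')$ by taking linear combinations. Set
$$Z=\{z:\ z_a(b)=0\text{ for all invalid }(a,b),\text{ and }\hat z\text{ is }\mathrm{SL}_2(\mathbb F)\text{-invariant}\}.$$
These are integer linear constraints, so a basis can be computed in time $q^{O(m)}$.

**The honest vector.** If φ is satisfiable, let $\Gamma_*$ be the unique solution from Lemma 5, and put $\ell(a)=\Gamma_*a$. Since $\langle a,\Gamma_*a\rangle=0$ for all $a$, the form $\langle\Gamma_*a,a'\rangle$ is alternating. Hence $\hat h_\ell(a,a')=\chi(\langle\Gamma_*a,a'\rangle)$ is $\mathrm{SL}_2$-invariant, and $h_\ell\in Z$.

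**A peaked vector gives a cone.** Let $z\in Z$ be a unit vector. Put $z^\circ=z^{-\ell}$ if φ is satisfiable and $z^\circ=z$ otherwise. Suppose for contradiction that $\operatorname{peak}(z^\circ)>\tau$.

Invariance under diagonal matrices gives $z_{\lambda a}(\lambda b)=z_a(b)$ for $\lambda\neq0$. The same holds for $z^\circ$. So for $a\ne0$ we can choose $f(a)$ maximizing $|z^\circ_a(\cdot)|$, with $f(\lambda a)=\lambda f(a)$. The block $a=0$ contributes at most $q^{-m/2}\le\tau/2$ to the peak. After possibly replacing $z$ by $-z$, the set
$$S=\{(a,f(a)):a\ne0,\ z^\circ_a(f(a))>0\}$$
has an indicator $w\in\mathcal H$ with $\langle z,w\rangle\ge\beta:=\tau/4$.

The set $S$ is $\mathbb F^\times$-invariant and consists of valid points. It is disjoint from the graph of $\Gamma_*$, if that exists. Since $\|w\|^2=|S|/q^m$,
$$\beta^2q^m\le|S|\le q^m.$$

**The cone has large energy.** We have $\hat w(a,a')=\chi(\langle f(a),a'\rangle)$ if $(a,f(a))\in S$, and $\hat w(a,a')=0$ otherwise. Validity gives $\langle a,f(a)\rangle=0$ on $S$. So $\hat w$ is invariant under the subgroup $\mathcal B$ of maps
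$$(a,a')\mapsto(\lambda a,\ \lambda^{-1}a'+\mu a).$$

This subgroup has index $q+1$, and $\mathrm{SL}_2(\mathbb F)=\mathcal B\sqcup\mathcal Bs\mathcal B$, where $s$ swaps $a$ and $a'$. Averaging over the group is an orthogonal projection that fixes $\hat z$. Hence
$$\beta^2\le\mathbb E_g\langle\hat w,g\hat w\rangle=\frac{\|w\|^2}{q+1}+\frac q{q+1}\langle\hat w,s\hat w\rangle .$$
For large $q$ this gives $\langle\hat w,s\hat w\rangle\ge\beta^2/2$.

Let $\omega((a,b),(a',b'))=\langle b,a'\rangle+\langle a,b'\rangle$, a nondegenerate form. Put $\phi(u)=\sum_{u'\in S}\chi(\omega(u,u'))$. The last inequality says that $\sum_{u\in S}\phi(u)\ge\beta^2q^{2m}/2$. By character orthogonality and Hölder's inequality,
$$q^{2m}\,\mathsf E(S)=\sum_{u\in\mathbb F^{2m}}\phi(u)^4\ge\frac{(\beta^2q^{2m}/2)^4}{|S|^3}.$$
As $|S|\le q^m$, we get $\mathsf E(S)\ge(\beta^8/16)|S|^3$.

**Decoding.** Lemma 6 gives an $\mathbb F$-subspace $H$ and a constant $\eta'$ depending only on τ. For large $q$,
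$$|H|\le q^m/\eta'<q^{m+1},\qquad|S\cap H|\ge\eta'\beta^2q^m>2q^{m-1}.$$
Distinct points of $S$ have distinct first coordinates. So $H$ has dimension at most $m$ and projects onto all of $\mathbb F^m$. It is therefore the graph of a matrix Γ.

For each $Q\in\mathcal Q$, the quadratic polynomial $Q(a,\Gamma a)$ vanishes on more than a $2/q$ fraction of $\mathbb F^m$. By the Schwartz–Zippel lemma it vanishes identically. Thus φ is satisfiable and $\Gamma=\Gamma_*$. But $S$ meets the graph of Γ, a contradiction. ∎

## 5. Proof of Theorem 2

### 5.1 Hardness

Uniqueness is not needed here, so we can start from Smooth Label Cover. An instance is a regular graph on $V$, with maps $\pi_{ev}:\Sigma\to\Sigma'$ for each edge $e$ and endpoint $v$. A labeling ℓ satisfies $e=uv$ if $\pi_{eu}(\ell(u))=\pi_{ev}(\ell(v))$. We use the following theorem of [GRSW16], as stated in [BRS17].

> For all $\zeta,\gamma>0$, it is NP-hard to distinguish satisfiable instances from instances in which every labeling satisfies less than a ζ fraction of the edges. This holds for constant-size alphabets and with three further properties. All fibers of $\pi_{ev}$ have size at most $t=t(\zeta)$. At each vertex, any two distinct labels collide on at most a γ fraction of the incident edges. Every vertex set of density α spans at least an $\alpha^2/2$ fraction of the edges.

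The next lemma is essentially the decoding argument of those papers.

**Lemma 7.** *For every $\tau>0$ there is a constant-size Σ for which it is NP-hard, given a rational subspace $Z\subseteq\mathcal H$, to distinguish:*

- *YES: $Z$ contains $h_\ell$ for some labeling ℓ.*
- *NO: $\operatorname{peak}(z)\le\tau\|z\|$ for all $z\in Z$.*

*Proof.* Set $\beta=\tau/4$, $\zeta=\beta^{12}/4$, $L=16t^2/\beta^4$ and $\gamma=4\beta^4/L^2$. Let $Z$ consist of those $z$ for which, on every edge $uv$, the sums of $z_u$ and $z_v$ over corresponding fibers agree. The YES case is immediate.

Suppose a unit vector $z\in Z$ has peak greater than τ. Let $V_0$ be the set of vertices with $\|z_v\|_\infty\ge\beta$ and $\|z_v\|_2\le1/\beta$. The other vertices contribute at most $2\beta$ to the peak. By Cauchy–Schwarz, $V_0$ has density at least $4\beta^2$, so it spans at least an $8\beta^4$ fraction of the edges.

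Each $v\in V_0$ has at most $L$ labels with $|z_v(a)|\ge\beta/(4t)$. Discard the edges on which two such labels at the same endpoint collide. This removes at most a $\gamma L^2=4\beta^4$ fraction of all edges.

On a remaining edge $uv$, the fiber containing a largest entry of $z_u$ has sum at least $3\beta/4$ in absolute value. So the corresponding fiber at $v$ contains an entry of magnitude at least $\beta/2$.

Label each $v\in V_0$ randomly by one of its at most $4/\beta^4$ entries of magnitude at least $\beta/2$. In expectation this satisfies at least a $4\beta^4(\beta^4/4)^2=\zeta$ fraction of the edges, which excludes the NO case. ∎

*Proof of Theorem 2(a).* Choose δ small in terms of κ and η, with $1/\delta$ an integer. Take $J,\tau$ from Lemma 3 with $\rho_0=\delta$, and $Z$ from Lemma 7. With $M_*=J^{2J}$, realize the sampler on the uniform probability space
$$\Omega=[J]\times V^{M_*}\times[M_*/\delta]^{[M_*]\times\Sigma},$$
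setting $\xi_{i,a}=1$ when the corresponding entry is at most $M_*/M$. This space has polynomial size. Put $k=\delta|\Omega|$.

Let $F:Z\to L^2(\Omega)$ be the map $z\mapsto F_z$. The matrix $K=FF^*$ is rational and computable in polynomial time, and $0\preceq K\preceq I$ by (1). Hence
$$H=I-(1-1/\kappa)K$$
has spectrum in $[1/\kappa,1]$.

Factor $H=A^TA$ over the rationals. To do this, compute an $LDL^T$ decomposition and write each diagonal entry as a sum of rational squares using binary expansion. Put $b=AH^{-1}\mathbf 1$. We obtain an objective of the form used in [LMW26]:
$$\operatorname{gain}(x)=2\cdot\mathbf 1^Tx-x^THx=|\Omega|\,\big(2\,\mathbb Ex-\langle x,Hx\rangle\big).$$

**YES case.** Let $Y=\sum_i\xi_{i,\ell(v_i)}$, viewed as a vector indexed by Ω. Then $\mathbb EY=\delta$, so $Y$ is $k$-sparse. Also $\delta(1-\delta)\le\operatorname{Var}Y\le\delta$ and $F_{h_\ell}=(Y-\delta)/\sqrt\delta$. Therefore
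$$\langle Y,KY\rangle\ge\langle Y,F_{h_\ell}\rangle^2=(\operatorname{Var}Y)^2/\delta\ge\delta-2\delta^2.$$
Since $\mathbb EY^2\le\delta+\delta^2$, we get $\langle Y,HY\rangle\le\delta/\kappa+3\delta^2$. Thus
$$\operatorname{gain}(\kappa Y)\ge(1-3\kappa\delta)\,\kappa k.$$

**NO case.** Let $S\subseteq\Omega$ have size $s\le\kappa k$. Lemma 3 gives
$$\|F^*\mathbf 1_S\|=\sup_{z\in Z,\ \|z\|\le1}\mathbb EF_z\mathbf 1_S\le C_1\psi(\kappa\delta).$$
For $0\le u\le1-1/\kappa$ we have $(1-u)^{-1}\le1+\kappa u$, so $(H_{SS})^{-1}\preceq I+\kappa K_{SS}$. The best gain of a vector supported on $S$ is therefore
$$\mathbf 1^T(H_{SS})^{-1}\mathbf 1\le s+\kappa|\Omega|\,\|F^*\mathbf 1_S\|^2\le s+C_1^2\kappa^3\delta\ln\!\big(e/(\kappa\delta)\big)\,k.$$
For small δ, both cases give the claimed bounds. ∎

This construction also shows that certifying resilience is NP-hard, which [HL19] proved under SSEH. Take δ to be a power of $1/4$, and define $X$ on Ω as in Section 3. In the NO case it is $(C\psi(\delta),\delta)$-resilient. In the YES case, conditioning on $Y=0$ moves its mean by at least $\sqrt\delta$.

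### 5.2 The matching algorithm

We combine the perspective relaxation [PWE15] with a variant of pipage rounding [AS04]. See [YL26] for recent relaxation-based algorithms for sparse ridge regression.

*Proof of Theorem 2(b).* Let $H=A^TA$, $c=A^Tb$ and $\lambda=1/\kappa$. For $z\in[0,1]^n$ with $\sum z_i\le k$, define
$$R(x,z)=\operatorname{gain}(x)-\lambda\sum_ix_i^2(1/z_i-1)=2c^Tx-x^T(H-\lambda I)x-\lambda\sum_ix_i^2/z_i.$$
If $z_i=0$, we require $x_i=0$ and omit that coordinate. The function $R$ is jointly concave. Its maximum is at least $\mathrm{OPT}_k$, as seen by taking $z$ to indicate an optimal support.

For fixed $z$, the maximum over $x$ is $c^T(\lambda I+D_z(H-\lambda I))^{-1}D_zc$, where $D_z=\operatorname{diag}(z)$. This is a concave, efficiently computable function on the cube. The ellipsoid method therefore finds rational $(x,z)$ with $R(x,z)\ge\mathrm{OPT}_k-\epsilon_0$.

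Put
$$\alpha=\min\Big\{1,\frac{\theta\lambda}{1+1/r}\Big\},\qquad p_i=\frac{\theta z_i}{1+(\theta-1)z_i},\qquad w_i=\frac{\alpha x_i}{p_i}.$$
Then $p_i\le1$, $\sum p_i\le\theta k$ and $1/p_i-1=(1/z_i-1)/\theta$. Define
$$\Phi(y)=\operatorname{gain}(w\circ y)-(1+1/r)\sum_iw_i^2y_i(1-y_i).$$
By concavity, $\operatorname{gain}(\alpha x)\ge\alpha\operatorname{gain}(x)$. So
$$\Phi(p)=\operatorname{gain}(\alpha x)-\frac{(1+1/r)\alpha^2}{\theta}\sum_ix_i^2(1/z_i-1)\ge\alpha R(x,z).$$

We now round $y=p$ without decreasing Φ. The quadratic part of Φ is
$$Q(u)=(1+1/r)\sum_iw_i^2u_i^2-(w\circ u)^TH(w\circ u).$$
Suppose $T$ is a set of $r+1$ fractional coordinates of $y$. Since $H_{ii}\le1$,
$$\sum_{\{i,j\}\subseteq T}Q(e_i-e_j)=(r+1)\sum_{i\in T}w_i^2(1-H_{ii})+w_T^TH_{TT}w_T\ge0.$$
So Φ is convex along some direction $e_i-e_j$. Move along this line to its better endpoint in the cube. This preserves $\sum y_i$ and makes another coordinate integral.

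When at most $r$ fractional coordinates remain, round each to its better endpoint. This does not decrease Φ, because $Q(e_i)\ge0$. The final $y\in\{0,1\}^n$ has at most $\theta k+r$ ones, and
$$\operatorname{gain}(w\circ y)=\Phi(y)\ge\alpha\,\mathrm{OPT}_k-\epsilon_0.\qquad∎$$
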